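# A 0.531-approximation for Maximum Planar Subgraph

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a deterministic polynomial-time algorithm that finds, in any graph, a planar subgraph with at least 0.531 times the maximum possible number of edges. The best previous ratio was 4/9 + 1/747 < 0.446. The same method gives ratio 1/4 − η, for every η > 0, for finding a plane subgraph with the most triangular faces. This improves the ratio 1/6.

## 1. Introduction

Maximum Planar Subgraph (MPS) asks for a planar subgraph of a given simple graph with as many edges as possible.

**Previous results.** A spanning tree gives ratio 1/3. Călinescu, Fernandes, Finkler and Karloff [4] obtained 4/9 from a maximum triangular cactus, and proved that the problem is Max SNP-hard. Their ratio stood from 1996 until Călinescu and Uniyal [7] raised it to 4/9 + 1/747 in 2024.

There is a natural barrier at 1/2. Subgraphs whose blocks have bounded size cannot guarantee more than 1/2, however they are computed [3]. The graphs $K_{2,t}$ already show this.

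Maximum Planar Triangles (MPT) asks for a subgraph and a plane drawing of it with as many triangular faces as possible. Chalermsook and Schmid [8] introduced it and gave ratio 1/11. Chalermsook, Schmid and Uniyal [9] obtained 1/6 and asked whether this can be improved.

To our knowledge, 4/9 + 1/747 and 1/6 are the best ratios previously known for these problems.

**New results.**

**Theorem 1.** MPS has a deterministic polynomial-time 0.531-approximation algorithm.

**Theorem 2.** For every fixed $\eta>0$, MPT has a deterministic polynomial-time $(1/4-\eta)$-approximation algorithm.

The running times have very large constant exponents, so the algorithms are not practical.

**Method and credits.** Our algorithm resembles in outline the scheme that Călinescu, Kaul and Kudarzi [6] use for outerplanar subgraphs. They solve a tractable packing problem, greedily add small blocks on vertices that are not yet connected to one another, and finally connect the result. They compare the cyclomatic number of the output with the face counts of an optimum. They also suggest using larger blocks.

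We also use three phases and this accounting, with three differences.

1. The packing problem is a linear program over large constant-size *pieces*, and its solution steers the greedy phase. A decomposition lemma shows that pieces attached at two vertices capture almost all of an optimum.
2. Many pieces may be added at once on the same two attachment vertices. This creates the unbounded blocks needed to pass 1/2.
3. The greedy phase counts edges at first and triangles later.

Unbounded blocks on two base vertices were used for series-parallel subgraphs in [5]. Giving each vertex to the first sampled set that contains it comes from [10]; see also [1]. Sampling small components from an LP is familiar from Steiner tree [2]. The greedy rule is a pessimistic estimator in the sense of [12].

**Conventions.** For MPS we may assume that $G=(V,E)$ is connected. Let $n=|V|$, so that $n-1\le \mathrm{opt}\le 3n$. Fix a large integer $\lambda$ and put $\varepsilon=\lambda^{-2}$. Constants hidden in $O(\cdot)$ are absolute.

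Let $\mu(F)$ be the cyclomatic number of $F$, that is, the dimension of its cycle space. We use the following standard facts.

- We have $\mu(F)\ge |E(F)|-|V(F)|$. Deleting an edge lowers $\mu$ by at most 1, and $\mu$ is superadditive over edge-disjoint subgraphs.
- A planar subgraph $F$ of $G$ extends, by adding bridges, to a connected spanning planar subgraph with $n-1+\mu(F)$ edges.
- Gluing two planar graphs along at most one vertex, or along one common edge, gives a planar graph.
- (Lipton and Tarjan [11].) There is a constant $C\ge1$ such that, for every $s\ge1$, every $n$-vertex planar graph has a set of at most $Cn/\sqrt s$ vertices whose removal leaves components of at most $s$ vertices.

## 2. Pieces

A *$(d,K)$-piece* $P$ of a graph consists of

- an ordered pair $(a_P,b_P)$ of distinct vertices, the *anchors*;
- a nonempty set $S_P$ of at most $K$ other vertices, the *body*;
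- a set $E_P$ of edges of the graph, each with one end in $S_P$ and the other in $S_P\cup\{a_P,b_P\}$.

We require that each body vertex meets at most $d$ edges of $E_P$, and that $E_P\cup\{a_Pb_P\}$ forms a planar graph. The pair $a_Pb_P$ need not be an edge of the host graph, and a piece need not be connected.

An edge of $E_P$ is a *spoke* if it meets an anchor, and *inner* otherwise. Let $h_P$ be the number of spokes and $e_P$ the number of inner edges.

**Lemma 3 (decomposition).** There is an integer $K=K(\varepsilon)$ with the following property. For every planar graph $H$ on $n\ge K$ vertices, there are an integer $1\le d\le K$ and a family of $(d,K)$-pieces of $H$ such that:

(a) the bodies are pairwise disjoint and contain no anchor of the family;

(b) there are at most $2\varepsilon n/d$ pieces;

(c) all but at most $3\varepsilon n$ edges of $H$ lie in pieces;

(d) for each $a$, at most three ordered pairs $(a,b)$ occur as anchor pairs.

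*Proof.* Put $s(d)=\lceil (Cd/\varepsilon)^2\rceil$. Define
$$d_0=1,\qquad d_{i+1}=\lceil 48\,d_i\,s(d_i)/\varepsilon\rceil,\qquad K=d_{\lceil 6/\varepsilon\rceil}.$$
The degrees of $H$ sum to less than $6n$. So for some $i<\lceil6/\varepsilon\rceil$, the vertices with degree in $(d_i,d_{i+1}]$ have total degree at most $\varepsilon n$. Set $d=d_i$, $s=s(d)$ and $D=d_{i+1}$.

Let $Z$ be the set of vertices of degree greater than $D$, enlarged to size two if it is smaller. Since $n\ge D$,
$$|Z|\le 6n/D\le \varepsilon n/(8ds).$$
We remove edges in three rounds, each costing at most $\varepsilon n$ edges.

*Round 1.* Delete all edges at vertices with degree in $(d,D]$. Every vertex outside $Z$ now has degree at most $d$.

*Round 2.* Apply the Lipton–Tarjan theorem to the current graph minus $Z$. It gives at most $\varepsilon n/d$ vertices, and we delete all edges at them. Call the components of the resulting graph minus $Z$ *clusters*. Each cluster has at most $s$ vertices and meets at most $ds$ edges.

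*Round 3.* Suppose $p$ clusters have at least three neighbours in $Z$. Contracting them gives a bipartite planar graph, so $3p\le2(p+|Z|)$ and $p\le 2|Z|$.

Let $R$ be the graph on $Z$ in which $ab$ is an edge if some cluster has neighbourhood exactly $\{a,b\}$. Choose one such cluster as the *witness* of $ab$. The graph $R$ is a minor of $H$, so there are at most $3|Z|$ witnesses.

Discard the $p$ clusters and the witnesses, with their incident edges. Also discard all edges inside $Z$. This costs at most $5|Z|ds+3|Z|\le\varepsilon n$ edges.

*Forming the pieces.* Extend $R$ to a connected planar graph on $Z$. Every subgraph of it has at most three times as many edges as vertices, so Hall's theorem gives an orientation with outdegrees at most 3. Assign each remaining cluster to an arc $(a,b)$ such that $\{a,b\}$ contains its neighbourhood.

The clusters assigned to $(a,b)$, with their incident edges and the edge $ab$, form a planar graph. Indeed, if some of them are adjacent to both $a$ and $b$, then these form with $ab$ a minor of $H$, obtained by contracting the witness into $a$. The other clusters attach along at most one vertex.

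Group the clusters of each arc into bodies of fewer than $2s\le K$ vertices, all but at most one of which have at least $s$ vertices. Each body, with its remaining incident edges, is a piece. There are at most $n/s+3|Z|\le2\varepsilon n/d$ pieces. Properties (a), (c) and (d) hold by construction. ∎

A triangle in $E_P$ has two or three body vertices, because $a_Pb_P\notin E_P$.

**Lemma 4 (triangles).** Every piece $P$ contains a set $\mathcal T_P$ of at most $2|S_P|$ triangles, linearly independent in the cycle space, with the following property. If $t_i$ of them have exactly $i$ body vertices, then
$$\frac{t_2}{16}+\frac{t_3}{24}\ \ge\ \frac{h_P+e_P}{8}+\frac{h_P}{48}-\frac{7|S_P|}{24}.$$

*Proof.* Extend $E_P\cup\{a_Pb_P\}$ to a simple plane triangulation on $S_P\cup\{a_P,b_P\}$. It has $3|S_P|$ edges and $2|S_P|$ faces. Call its $\delta=3|S_P|-h_P-e_P$ edges outside $E_P$ *new*. The edge $a_Pb_P$ is new.

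Let $\mathcal T_P$ consist of the boundaries of the faces with no new edge. These faces are a proper subset of all faces, so their boundaries are linearly independent. Each new edge lies on two faces, so $t_2+t_3\ge2|S_P|-2\delta$.

Exactly two faces contain both anchors. Hence the number of faces containing an anchor is $\deg a_P+\deg b_P-2\ge h_P$, and so $t_2\ge h_P-2\delta$. Add $1/24$ of the first inequality to $1/48$ of the second. ∎

Fix such a set $\mathcal T_P$ for each piece, and call its triangles *listed*.

## 3. The linear program

Graphs with fewer than $\max(K,\lambda)$ vertices are solved by brute force. Otherwise the algorithm tries every $d\in\{1,\dots,K\}$ and returns the best result.

For a given $d$, enumerate the polynomially many $(d,K)$-pieces of $G$. Let $\mathcal P_{ab}$ be the set of pieces with anchor pair $(a,b)$. Solve the following LP, with variables $x_P\ge0$ for pieces and $y_{ab}\ge0$ for ordered pairs of distinct vertices:

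$$
\begin{aligned}
\text{maximize}\quad&\textstyle\sum_P (h_P+e_P)\,x_P\\
\text{subject to}\quad&\textstyle\sum_{P:\,v\in S_P}x_P\le1&&\text{for all }v,&&(1)\\
&\textstyle\sum_{P\in\mathcal P_{ab}:\,v\in S_P}x_P\le y_{ab}&&\text{for all }v\text{ and }a\ne b,&&(2)\\
&\textstyle\sum_{b\neq a}y_{ab}=3&&\text{for all }a,&&(3)\\
&\textstyle\sum_Px_P\le 2\varepsilon n/d.&&&&(4)
\end{aligned}
$$

Apply Lemma 3 to an optimal spanning planar subgraph. Set $x_P=1$ on its pieces and $y_{ab}=1$ on their anchor pairs, and then raise $y$ until (3) holds. This is feasible. So for some $d$ the optimal LP value satisfies
$$\mathrm{val}\ \ge\ \mathrm{opt}-3\varepsilon n.\tag{5}$$

Summing (1) over $v$ gives
$$\textstyle\sum_P|S_P|\,x_P\le n.\tag{6}$$

## 4. Assembling a planar graph

A *fragment* of $P$ consists of a possibly empty subset of $S_P$ (its body), one or both anchors of $P$, and all edges of $E_P$ among these vertices. It is *single* or *double* according to its number of anchors.

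A list of fragments is *legal* if

- the bodies are pairwise disjoint, and
- double fragments with the same first anchor have the same second anchor.

An anchor of one fragment may lie in the body of another. To *trim* a list, let $Z$ be the set of all anchors of its fragments. From each fragment, delete those of its body vertices that lie in $Z$.

**Lemma 5.** Take a legal list of $q$ fragments, each labelled *early* or *late*. Let

- $m_1$ be the sum of the numbers of edges of the early fragments;
- $U_1$ be the set of vertices in no early body;
- $t$ be the sum of the numbers of listed triangles contained in the late fragments.

Then one can construct in polynomial time a planar subgraph of $G$ with at least $m_1+|U_1|+t-4dq-1$ edges.

*Proof.* Trim the list. We have $|Z|\le2q$, and each vertex lies in at most one body. So trimming deletes at most $2dq$ edges in total. Afterwards each body vertex belongs to only one fragment, so the trimmed fragments are edge-disjoint. Let $F$ be their union.

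Consider the graph on $Z$ formed by the anchor pairs of the double fragments. It has an orientation with outdegrees at most 1. Each of its components therefore has at most one cycle, so it is planar. Glue each trimmed double fragment, with its edge $ab$ added, onto the edge $ab$ of this graph. Glue each trimmed single fragment onto its anchor. The result is planar and contains $F$.

The trimmed early fragments cover at most $n-|U_1|+2q$ vertices. Before trimming, each late fragment has cyclomatic number at least its number of listed triangles. Hence
$$\mu(F)\ \ge\ m_1-(n-|U_1|+2q)+t-2dq.$$
Now extend $F$ to a connected spanning planar subgraph with $n-1+\mu(F)$ edges. ∎

## 5. A random step

Fix a feasible solution $(x,y)$. We first describe a random way to extend a legal list. Section 6 replaces it by a greedy choice.

Put $M=100n$. Let $I$ be the least integer for which
$$c:=1-(1-1/M)^I\ \ge\ 0.46,$$
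and put $r=3/c$. Then
$$0.46\le c\le0.47,\qquad 6<r<6.53,\qquad I\le0.7M\le2cM.$$

A *state* is a pair $(U,Q)$ of vertex sets. The set $U$ consists of the vertices not yet used in a body. The set $Q$ consists of the vertices that may still start a batch, as defined next.

**Batches.** Let $a\in Q$ and $y_{ab}>0$. For $P\in\mathcal P_{ab}$ put $z_P=x_P/y_{ab}$. For $v\in V$ put
$$\ell_v=\sum_{P\in\mathcal P_{ab}:\,v\in S_P}z_P.$$
By (2), $\ell_v\le1$. An *$(a,b)$-batch* makes $I$ independent draws. Each draw is

- the piece $P\in\mathcal P_{ab}$, with probability $z_P/M$, in which case it *hits* every vertex of $S_P$;
- a *blank* at $v$, with probability $(1-\ell_v)/M$, in which case it hits only $v$;
- nothing, with the remaining probability.

The piece and blank probabilities sum to at most $n/M$. Each draw hits each vertex with probability exactly $1/M$.

Each draw of a piece $P$ produces a double fragment of $P$. Its body consists of the vertices of $S_P\cap U$ not hit by an earlier draw of this batch. At the end of the batch, these bodies are removed from $U$, and $a$ is removed from $Q$. A vertex of $U$ first hit by a blank stays in $U$.

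**The step.** A *random step* performs at most one of the following actions.

- For each $a\in Q$ and each $b$ with $y_{ab}>0$: with probability $y_{ab}/(cM)$, perform an $(a,b)$-batch.
- For each $P$ with $a_P\notin Q$ and each of its two anchors: with probability $x_P/(2M)$, produce the single fragment with that anchor and body $S_P\cap U$, and remove this body from $U$.

By (3) and (6), these probabilities sum to at most $(r+1)n/M<1$. Each vertex starts at most one batch, so any sequence of steps produces a legal list.

**Statistics.** An edge or listed triangle of $P$ is *alive* if all its vertices in $S_P$ belong to $U$. Give each edge and listed triangle of $P$ the weight $x_P$. The following statistics are total weights, summed over pieces. The last column is used in Lemma 6.

| Statistic | Objects counted | Rate $s$ |
|---|---|---|
| $A$ | alive spokes | $1$ |
| $A^\circ$ | alive spokes of pieces with $a_P\in Q$ | $r+1$ |
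| $B$ | alive inner edges | $2$ |
| $B^\circ$ | all inner edges, alive or not, of pieces with $a_P\in Q$ | $r$ |
| $T_2$ | alive listed triangles with two body vertices | $2$ |
| $T_3$ | alive listed triangles with three body vertices | $3$ |

We also treat $|U|$ as a statistic of rate 1.

**Lemma 6.** A random step from any state has the following properties.

(i) If a statistic $Y$ has rate $s$, its new value $Y'$ satisfies $\mathbb E Y'\ge(1-s/M)Y$. For $B^\circ$, equality holds.

(ii) The expected number of fragments produced is at most $2\sum_Px_P/M$.

(iii) The expected total number of edges in these fragments is at least
$$\frac1M\Big(\frac A2+\frac{A^\circ}2+B-\frac c2B^\circ\Big).$$

(iv) If $Q=\emptyset$, the expected number of listed triangles in these fragments is $(T_2/2+T_3)/M$.

*Proof.* By (2), pieces in $\mathcal P_{ab}$ with $y_{ab}=0$ have $x_P=0$, so we ignore them.

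(i) In an $(a,b)$-batch, a vertex $v\in U$ leaves $U$ exactly when it is first hit by a piece. This has probability
$$\sum_{i=0}^{I-1}(1-1/M)^i\,\frac{\ell_v}{M}=c\,\ell_v.$$
The batch is performed with probability $y_{ab}/(cM)$. So each piece $P$ with $v\in S_P$ and $a_P\in Q$ contributes $x_P/M$ to the probability that $v$ leaves $U$. Each such piece with $a_P\notin Q$ also contributes $x_P/M$. By (1), $v$ leaves $U$ with probability at most $1/M$.

By (3), each $a\in Q$ leaves $Q$ with probability exactly $r/M$. This gives the equality for $B^\circ$. The inequalities follow from the union bound.

(ii) A piece with $a_P\in Q$ produces in expectation
$$\frac{y_{ab}}{cM}\cdot\frac{Iz_P}{M}\le\frac{2x_P}M$$
fragments. A piece with $a_P\notin Q$ produces $x_P/M$.

(iii) Let $P\in\mathcal P_{ab}$ with $a\in Q$, and condition on an $(a,b)$-batch. A given alive spoke of $P$ appears in a fragment of $P$ with probability
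$$\frac{z_P}M\sum_{i=0}^{I-1}(1-1/M)^i=cz_P.$$
A given alive inner edge does so with probability at least
$$\frac{z_P}M\sum_{i=0}^{I-1}(1-2/M)^i=z_P\,\frac{1-(1-2/M)^I}2\ \ge\ z_P\,\frac{1-(1-c)^2}2=c\Big(1-\frac c2\Big)z_P.$$
Without the conditioning, these quantities become $x_P/M$ and $(1-c/2)x_P/M$.

If $a_P\notin Q$, the corresponding probabilities are $x_P/(2M)$ and $x_P/M$. Sum over all alive edges of all pieces. The weight of the alive inner edges of pieces with $a_P\in Q$ is at most $B^\circ$, which gives (iii).

(iv) An alive listed triangle with two body vertices lies in one of the two single fragments of $P$. One with three body vertices lies in both. ∎

## 6. The greedy phase

Let $J_1$ be the least integer with $(1-1/M)^{J_1}\le1/2$, and let $J_2=\lambda M$. Start from $U=Q=V$ and run two stages.

- **Stage 1** has $J_1$ steps, and its fragments are early. The *score* of a step is the total number of edges in its fragments, minus $4d$ per fragment.
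- **Stage 2** sets $Q=\emptyset$ and has $J_2$ steps. Its fragments are late. The score of a step is the number of listed triangles in its fragments, minus $4d$ per fragment.

By Lemma 5, the final planar subgraph has at least
$$(\text{total score})+|U_1|-1\tag{7}$$
edges, where $U_1$ is the set $U$ at the end of Stage 1.

By (4) and Lemma 6(ii), the expected penalty in a random step is at most $w:=16\varepsilon n/M$. Define
$$\theta_s(j)=(1-s/M)^j,\qquad \gamma_s(j)=\frac{1-\theta_s(j)}s.$$
The potential of a state with $j$ steps left in Stage 2 is
$$\Phi_j=\tfrac12\gamma_2(j)\,T_2+\gamma_3(j)\,T_3-jw.$$
The potential with $j$ steps left in Stage 1 is
$$
\begin{aligned}
\Psi_j={}&\tfrac12\gamma_1(j)\,A+\tfrac12\gamma_{r+1}(j)\,A^\circ+\gamma_2(j)\,B-\tfrac c2\gamma_r(j)\,B^\circ\\
&+\theta_1(j)\,|U|+\tfrac12\theta_2(j)\gamma_2(J_2)\,T_2+\theta_3(j)\gamma_3(J_2)\,T_3-(j+J_2)w.
\end{aligned}
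$$
Note that $\Phi_0=0$, that $\Psi_0=|U|+\Phi_{J_2}$, and that $\Phi_j$ does not depend on $Q$.

**Lemma 7.** Let $j\ge1$ steps remain in the current stage, and let a prime denote evaluation in the new state. One can find deterministically, in polynomial time, an outcome of the random step such that
$$\text{score}+\Psi'_{j-1}\ge\Psi_j\ \text{ in Stage 1},\qquad \text{score}+\Phi'_{j-1}\ge\Phi_j\ \text{ in Stage 2}.$$

*Proof.* We first show that the inequalities hold in expectation. We have
$$\theta_s(j)=(1-s/M)\,\theta_s(j-1),\qquad \gamma_s(j)=\frac1M+(1-s/M)\,\gamma_s(j-1).$$
In both potentials, a statistic of rate $s$ is multiplied by a constant times $\theta_s(j)$ or $\gamma_s(j)$. These constants are nonnegative except for that of $B^\circ$, for which Lemma 6(i) is an equality.

So Lemma 6(i) accounts for all the terms with a factor $1-s/M$. By Lemma 6(iii) and (iv), the expected score is at least the sum of the remaining $1/M$ terms, minus $w$. This proves the inequalities in expectation.

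To find a good outcome, first choose the action, possibly doing nothing, that maximizes the conditional expectation of the left side. There are polynomially many actions. If the chosen action is a batch, fix its draws one at a time without decreasing the conditional expectation.

It remains to compute these expectations. For a batch, the left side is a constant plus a linear combination of polynomially many indicators of events of two kinds:

- draw $i$ is $P$, and no earlier draw hits a given set of at most two vertices;
- no vertex in a given set of at most three vertices is first hit by a piece.

Given any initial sequence of draws, the probability of such an event is computed by dynamic programming over the remaining draws. For each of the at most three vertices, record whether it is unhit, first hit by a blank, or first hit by a piece. All numbers involved are rationals of polynomial bit length. ∎

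The algorithm takes every step according to Lemma 7 and then applies Lemma 5.

## 7. Proof of Theorem 1

Telescoping Lemma 7 over both stages gives
$$(\text{total score})+|U_1|\ \ge\ \Psi_{J_1},$$
where the right side is evaluated at $U=Q=V$. By (7), the output has at least $\Psi_{J_1}-1$ edges.

In this initial state,
$$A=A^\circ=\sum_Ph_Px_P,\qquad B=B^\circ=\sum_Pe_Px_P,\qquad A+B=\mathrm{val}.$$
All statistics are $O(n)$, by (6) and planarity of the pieces. We also have the following estimates.

- Since $J_1=M\ln2+O(1)$, we have $\theta_s(J_1)=2^{-s}+O(1/M)$ for $1\le s\le8$.
- For $s=2,3$, we have $\gamma_s(J_2)\ge(1-e^{-2\lambda})/s$.
- We have $\frac c2\gamma_r(J_1)\le \frac c{2r}=\frac{c^2}6$.
- We have $(J_1+J_2)w\le16(1+\lambda)\varepsilon n=O(n/\lambda)$.

As $n\ge\lambda$, the number of output edges is therefore at least
$$\frac n2+\Big(\frac14+\frac{1-2^{-r-1}}{2(r+1)}\Big)A+\Big(\frac38-\frac{c^2}6\Big)B+\frac{T_2}{16}+\frac{T_3}{24}-O(n/\lambda).$$

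Multiply the inequality of Lemma 4 by $x_P$, sum over $P$, and use (6). This gives
$$\frac{T_2}{16}+\frac{T_3}{24}\ \ge\ \frac{A+B}8+\frac A{48}-\frac{7n}{24}.$$
Hence the number of output edges is at least
$$\frac{5n}{24}+\Big(\frac{19}{48}+\frac{1-2^{-r-1}}{2(r+1)}\Big)A+\Big(\frac12-\frac{c^2}6\Big)B-O(n/\lambda).$$

Since $6<r<6.53$, the coefficient of $A$ is at least
$$\frac{19}{48}+\frac{127/128}{15.06}>0.3958+0.0658=0.4616.$$
Since $c\le0.47$, the coefficient of $B$ exceeds $0.463$.

Now take the value of $d$ for which (5) holds, and use $\mathrm{opt}/3\le n\le \mathrm{opt}+1$. The output has at least
$$\Big(\frac5{72}+0.4616-O(1/\lambda)\Big)\,\mathrm{opt}$$
edges. Since $5/72+0.4616>0.53104$, a sufficiently large absolute constant $\lambda$ gives ratio $0.531$.

For this $\lambda$, the number $K$ is a constant. The algorithm solves $K$ linear programs of polynomial size. For each, it makes $O(\lambda n)$ polynomial-time steps. ∎

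## 8. Proof of Theorem 2

Here $G$ need not be connected. Let $\tau$ be the optimum, and let $H$ be an optimal plane subgraph. Delete all vertices and edges of $H$ that lie on no triangular face. Then $H$ has $N\le3\tau$ vertices.

The algorithm tries all plane subgraphs with fewer than $K$ vertices, so we may assume $N\ge K>3$. In particular, distinct triangular faces of $H$ have distinct boundaries. The algorithm also tries all values of $N$ and $d$, and we consider the correct ones.

Make the following changes to the MPS algorithm.

- Let $\mathcal T_P$ be a largest set of triangles of $E_P$ that simultaneously bound faces in some plane drawing of the piece. It is found by brute force.
- Let the LP maximize $\sum_P|\mathcal T_P|\,x_P$.
- Replace $n$ by $N$ in (4) and in the numerator of $w$.
- Run only Stage 2, starting from $U=V$.

Lemmas 6 and 7 still hold, since their proofs use only that the listed objects are triangles of $E_P$.

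Apply Lemma 3 to $H$. At most $6\varepsilon N$ triangular faces have an edge outside the pieces. Consider any other triangular face. Each of its edges has an end in a body, so at least two of its vertices are body vertices. By Lemma 3(a), each of these belongs to only one piece. So the whole triangle lies in one piece, and it bounds a face in the drawing of that piece inherited from $H$.

The LP value, which equals $T_2+T_3$ in the initial state, is therefore at least $\tau-6\varepsilon N$. Suppose Stage 2 produces $q$ single fragments containing $t$ listed triangles in total. Lemma 7 gives
$$t-4dq\ \ge\ \Phi_{J_2}\ \ge\ \frac{1-e^{-2\lambda}}4(\tau-6\varepsilon N)-16\lambda\varepsilon N\ \ge\ \Big(\frac14-O(1/\lambda)\Big)\tau.$$

Draw each fragment as in its piece, and trim the list. Trimming deletes at most $q$ body vertices, each lying on at most $d$ listed triangles of its fragment. The surviving listed triangles still bound faces of their fragments.

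Combine the drawings one at a time. Each trimmed fragment shares at most one vertex with the earlier ones. It can therefore be inserted by merging one of its faces with one existing face, which destroys at most two triangular faces.

The final drawing has at least $t-dq-2q\ge t-4dq$ triangular faces. Taking $\lambda$ large in terms of $\eta$ proves the theorem. ∎
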